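\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
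\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Exotic monodromy of Wahl degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Wahl degeneration of a complex surface has no rational vanishing cycles. We show that its monodromy can nevertheless be an exotic diffeomorphism. For every Wahl singularity, we construct a degeneration of simply connected minimal projective surfaces, acquiring that singularity and no other, whose monodromy is topologically but not smoothly isotopic to the identity. For Du Val singularities this is impossible, by Brieskorn's theorem. The proof compares a parity constraint from Seiberg--Witten theory with the order of a modular unit at a cusp. We give applications to Dehn twists along lens spaces and to symplectic Torelli groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

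\subsection{Context and main theorem}

Let $\pi\colon \cX \to \Delta$ be a proper flat family of complex surfaces over a disc, with $X_t$ smooth for $t\neq 0$. Its monodromy $\varphi$ is a diffeomorphism of a general fibre $X$, defined up to isotopy. Assume that $X$ is simply connected. Then $\varphi$ is determined up to \emph{topological} isotopy by its action on $H_2(X;\bZ)$ \cite{Perron,Quinn,GGHKP}. A diffeomorphism which is topologically but not smoothly isotopic to the identity is called \emph{exotic}. We would like to know how singular $X_0$ has to be for the monodromy to be exotic.

Du Val singularities are not enough. If $X_0$ has no others and $\varphi$ acts trivially on homology, then the local monodromies are trivial in the relevant Weyl groups. The family then has a simultaneous resolution \cite{Atiyah,Brieskorn}, and so $\varphi$ is smoothly trivial. The next class to consider is that of quotient, i.e.~log terminal, singularities.

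\begin{question}\label{q:main}
Suppose that $X_0$ has only quotient singularities, and that $\varphi$ acts trivially on $H_2(X;\bZ)$. Is $\varphi$ smoothly isotopic to the identity?
\end{question}

\subsubsection*{Wahl degenerations}
For coprime integers $0<q<p$, the Wahl singularity $\frac{1}{p^2}(1,pq-1)$ is the fibre over $t=0$ of
\begin{equation}\label{eq:wahl}
t=uv-w^p \colon \bC^3/\mu_p \longrightarrow \bC,
\end{equation}
where $\mu_p$ acts with weights $(1,-1,q)$. The Milnor fibre is a rational homology ball $B_{p,q}$, bounded by the lens space $L(p^2,pq-1)$ \cite{Wahl}. We say that $\pi$ is a \emph{Wahl degeneration of type $(p,q)$} if it is a submersion away from one point, near which it is given by \eqref{eq:wahl}. This is the essential case of Question \ref{q:main}: after a finite base change and a birational modification, any smoothing of quotient singularities becomes a $\bQ$-Gorenstein smoothing of Wahl singularities \cite{KSB,BC}. Since $B_{p,q}$ has no rational homology, the hypothesis on $\varphi$ holds automatically.

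\subsubsection*{Main theorem}
We show that the answer to Question \ref{q:main} is no, for every Wahl singularity.

\begin{theorem}\label{thm:main}
Let $0<q<p$ be coprime. There is a Wahl degeneration $\cX\to\Delta$ of type $(p,q)$ with the following properties.
\begin{enumerate}
\item (Proposition \ref{prop:family}.) The general fibre $X$ is a simply connected minimal projective surface. It is homeomorphic to a K3 surface if $p$ is odd, and to $3\bC\bP^2\#19\overline{\bC\bP}{}^2$ if $p$ is even.
\item (Lemma \ref{lem:twist}.) The monodromy $\varphi$ is a Dehn twist along $L(p^2,pq-1)\subset X$, and is topologically isotopic to the identity.
\item (Theorem \ref{thm:nontrivial}.) No odd power of $\varphi$ is smoothly isotopic to the identity. This remains true after blowing up $X$ any number of times.
\end{enumerate}
\end{theorem}

Our obstruction takes values in $\bZ/2$, and we do not determine the order of $\varphi$.

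\begin{example}
For $p=2$ the singularity is the cone over the rational normal quartic, and $B_{2,1}$ is the disc cotangent bundle of $\mathbb{RP}^2$. The degeneration of $\bP^2$ to $\bP(1,1,4)$ is of this type. Its monodromy is smoothly trivial, because the symplectomorphism group of $\bP^2$ is connected \cite{Gromov}. Theorem \ref{thm:main} gives a degeneration with the same local model and exotic monodromy. Its general fibre is obtained from an elliptic K3 surface by a logarithmic transform of order six.
\end{example}

\subsubsection*{Earlier work}
The first exotic diffeomorphisms of four-manifolds are due to Ruberman \cite{Ruberman}. Kronheimer--Mrowka \cite{KM} proved that the Dehn twist along the neck of $K3\#K3$ is exotic, and Konno--Mallick--Taniguchi \cite{KMT} found exotic twists along Seifert manifolds. The first examples on closed irreducible four-manifolds were given by Baraglia--Konno \cite{BK_irreducible}. Recently, Kang--Park--Taniguchi \cite{KPT} showed that every homotopy K3 surface has an exotic diffeomorphism; see also \cite{Konno,YZ}.

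Closest to this paper is the work of Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz. In \cite{KLMM1,KLMM2} they prove that Milnor fibrations of many weighted homogeneous singularities have monodromy of infinite order. Their results concern Milnor fibres with $b^+>0$, whereas Milnor fibres of quotient singularities are negative definite. In \cite{KLMM3} they find exotic products of Dehn twists in Lagrangian spheres on closed four-manifolds. To our knowledge, Theorem \ref{thm:main} gives the first exotic monodromy for a degeneration of simply connected surfaces with only quotient singularities.

\subsection{Proof sketch}

\subsubsection*{The degeneration}
We use an elliptic surface with one multiple fibre $mF$, where $m=3p$, and let $F$ collide with a nodal fibre. The nearby torus fibres are reglued by translations, which are chosen to produce the given Wahl singularity. The local model is one of Kawamata's moderate degenerations \cite{Kawamata}; compare the description of logarithmic transforms as rational blowdowns in \cite{FS}.

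\subsubsection*{The obstruction}
For $0<j<m$, the inclusion $\cO\to\cO(jF)$ is an isomorphism on cohomology. This identifies the corresponding determinant lines over a circle in $\Delta$. If $\varphi$ were smoothly trivial, the family over that circle would extend to a smooth bundle over a disc, and each identification would have a degree $n_j\in\bZ$. We study these in two ways.
\begin{itemize}
\item The Seiberg--Witten moduli space over the disc is an orientable surface with one boundary circle. This forces $n_j$ to be even.
\item Using Quillen metrics, an integer linear combination of the $n_j$ can be computed on the elliptic curve $F$ alone. It is the order at $t=0$ of a product of Siegel functions, and equals $\pm1$.
\end{itemize}
The first step is a relative version of a congruence of Baraglia--Konno \cite{BK_families} for families over closed surfaces. The use of framed one-dimensional moduli spaces to obstruct isotopies goes back to \cite{KM}, and the Bismut--Freed theorem is used to compute such framings in \cite{KLMM3}. In our setting the moduli spaces over the circle come from K\"ahler geometry, so no gluing analysis is needed.

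\subsection*{Organisation of the paper}
The degenerations are constructed in Section \ref{sec:degeneration}. Section \ref{sec:parity} proves the parity constraint, for any family of simply connected surfaces with $p_g=1$. Section \ref{sec:quillen} contains the calculation with Quillen metrics, and finishes the proof of Theorem \ref{thm:main}. Applications are in Section \ref{sec:applications}.

\subsection*{Notation and conventions}
We fix coprime integers $0<q<p$, and let $a$ be the integer with $0<a<p$ and $aq\equiv1 \bmod p$. Set
$$
m=3p,\qquad \xi=e^{2\pi i/m},\qquad \zeta=\xi^3,\qquad \rho=\xi^p.
$$
We write $\Delta=\{|t|<\epsilon\}$, which we shrink when convenient, and $\Delta^*=\Delta\setminus\{0\}$. For a holomorphic line bundle $L$, we set $\lambda(L)=\bigotimes_i (\det H^i(L))^{(-1)^i}$. In a family this is taken fibrewise.

\section{The degeneration}\label{sec:degeneration}

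\subsection{Local model}

For $i\in\bZ$, set
$$
f_i=t+\rho^iw^p,\qquad Q=\zeta^af_0f_1f_2=\zeta^a(t^3+w^m).
$$
Let $V=\{(w,t) : |t|<\epsilon,\ |Q|<2r\}$. Here $\epsilon^3<r$, and $r$ is small enough that $|f_i|<1$ on $V$. Let $\cC\to V$ be obtained from the charts
$$
U_i=\{u_iv_i=f_i\}\subset\bC^2\times V,\qquad i\in\bZ,
$$
by the gluings $v_i=u_{i+1}^{-1}$. This is the usual family of chains of rational curves from the construction of the Tate curve \cite{Mumford}. The threefold $\cC$ is smooth, as $(u_i,v_i,w)$ are coordinates on $U_i$. Where $Q\neq0$, the fibre of $\cC\to V$ is $\bC^*$ with coordinate $z=u_0$, and $u_{i+1}=u_i/f_i$.

Define commuting automorphisms of $\cC$ by
\begin{align*}
\gamma&\colon U_i\to U_{i+1}, & (u,v,w,t)&\mapsto(u,v,\xi^{-1}w,t),\\
h&\colon U_i\to U_i, & (u,v,w,t)&\mapsto(\zeta^au,\zeta^{-a}v,\zeta w,t).
\end{align*}
They generate a group $\Gamma\simeq\bZ\times\bZ/p$, which commutes with the $\bC^*$ action scaling $z$. The action on $w$ gives a surjection $\Gamma\to\mu_m$. Its kernel is generated by $h\gamma^3$, which acts by $z\mapsto Qz$. As $|f_i|<1$, this kernel acts freely and properly discontinuously, and the quotient is proper over $V$. We obtain a proper map
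$$
(Q,t)\colon\ \cU=\cC/\Gamma\longrightarrow\{|Q|<2r\}\times\Delta.
$$
Let $F\subset\cU$ be the reduced divisor $w=0$, and let $F_t$ be its fibre over $t$.

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}
\item The map $t\colon\cU\to\Delta$ is a submersion away from one point, near which it is given by \eqref{eq:wahl}.
\item Let $t\neq0$. The fibre of $\cU_t$ over $Q=0$ is an irreducible nodal curve, and the fibre over $Q=\zeta^at^3$ is $mF_t$. All other fibres are $\bC^*/Q^{\bZ}$.
\item For $t\neq0$ we have $F_t=\bC^*/\langle t,\zeta\rangle$. Its normal bundle $N$ is the flat unitary line bundle with character
$$
t\mapsto\xi^{-1},\qquad \zeta\mapsto\zeta^q.
$$
In particular, $N$ has order $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stabilisers in $\Gamma$ are finite, so lie in $\langle h\rangle$. The points with non-trivial stabiliser are therefore the origins of the charts $U_i$, and these form a single orbit. They are also the only critical points of $t=u_iv_i-\rho^iw^p$. On $U_0$, the generator $h^q$ has weights $(1,-1,q)$. This proves (1).

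The map $V\to\{|Q|<2r\}\times\Delta$ is the quotient by $\mu_m$, and is unramified where $w\neq0$. If $Q=0$ and $t\neq0$, exactly one of $f_0,f_1,f_2$ vanishes. This gives (2).

Along $w=0$ we have $f_i=t$ for all $i$. There $\gamma$ acts by $z\mapsto tz$ and $h^q$ by $z\mapsto\zeta z$. They multiply the normal coordinate $w$ by $\xi^{-1}$ and $\zeta^q$ respectively, which gives (3).
\end{proof}

\subsection{Gluing by translations}

Let $S\to\bP^1$ be an elliptic K3 surface with a section and 24 nodal fibres. Near one of these, choose the coordinate $Q$ on the base so that $S$ is the Tate curve $\bC^*/Q^{\bZ}$ \cite[Chapter V]{BHPV}. We may assume that this holds for $|Q|<2r$.

Over $R=\{r<|Q|<2r\}\times\Delta$, the space $\cU$ is a torsor for the Tate curve. The sheaf of sections of the Tate curve over $R$ is $\cO/\Lambda$, for a local system of lattices $\Lambda$. As $R$ is Stein and homotopy equivalent to a circle, we have $H^1(R,\cO)=H^2(R,\Lambda)=0$, and so the torsor is trivial. Choose a trivialisation, and use it to glue $\cU$ to $(S\setminus\{|Q|\le r\})\times\Delta$. By Lemma \ref{lem:local}, the result is a Wahl degeneration $\pi\colon\cX\to\Delta$ of type $(p,q)$.

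\begin{proposition}\label{prop:family}
For $t\neq0$, the surface $X_t$ is simply connected and minimal, with $p_g=1$. It is homeomorphic to a K3 surface if $p$ is odd, and to $3\bC\bP^2\#19\overline{\bC\bP}{}^2$ if $p$ is even. The gluing can be chosen so that these surfaces are projective, and $\pi^{-1}(A)$ is K\"ahler for every relatively compact annulus $A\subset\Delta^*$.
\end{proposition}

\begin{proof}
The surface $X_t$ is elliptic over $\bP^1$, with 24 nodal fibres and one multiple fibre, of multiplicity $m$. Such a surface is simply connected, has $p_g=1$ and $K=(m-1)F_t$, and is spin exactly when $m$ is odd \cite{FM_book}. The homeomorphism type follows from \cite{Freedman}.

For the last claim we modify the gluing by a translation. On $|Q|<2r$, the holomorphic two-form of $S$ is $e(Q)\,dQ\wedge dz/z$, with $e$ nowhere zero. The same formula defines a $\Gamma$-invariant holomorphic two-form on $\cC_t$, away from the singular points of $\cC_0$. We thus get a two-form $\Omega_t$ on the smooth locus of $X_t$, depending holomorphically on $t\in\Delta$.

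For $t\neq0$, the surface $X_t$ is K\"ahler because $b_1=0$. So the class $\Phi$ of an elliptic fibre is non-zero in rational homology. As the Milnor fibre is a rational ball, there is an integral two-cycle $C$ in its complement with $C\cdot\Phi>0$. We can transport $C$ to all the fibres of $\pi$, and $P(t)=\int_C\Omega_t$ is holomorphic on $\Delta$.

Now compose the gluing map with the translation $z\mapsto z\exp(\nu(t)/Q)$, for a holomorphic function $\nu$ on $\Delta$. The new family is diffeomorphic to the old one by the translation $z\mapsto z\exp(\chi\nu/Q)$, where $\chi(|Q|)$ increases from $0$ to $1$ across the annulus. Under this diffeomorphism, $\Omega_t$ changes by
$$
\pm\,\nu(t)\,e(Q)\,Q^{-1}dQ\wedge d\chi .
$$
This form is pulled back from $\bP^1$, where its integral is $\pm2\pi i\,e(0)\nu(t)$. Hence $P(t)$ changes by $\pm2\pi i\,e(0)(C\cdot\Phi)\nu(t)$, and we can choose $\nu$ so that $P\equiv0$.

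The Poincar\'e dual of $C$ is now an integral class on $\pi^{-1}(\Delta^*)$ which has type $(1,1)$ on each fibre. Since $\Delta^*$ is Stein, and $R^2\pi_*\cO$ is a line bundle compatible with base change, this class maps to zero in $H^2(\pi^{-1}(\Delta^*),\cO)$. It is therefore the first Chern class of a holomorphic line bundle. The fibres of $\pi^{-1}(\Delta^*)\to\bP^1\times\Delta^*$ are irreducible curves, on which this bundle has positive degree. Over a neighbourhood of $\bar A$, its twist by a large power of $\cO_{\bP^1}(1)$ is thus $\pi$-ample. Both claims follow.
\end{proof}

We fix such a gluing from now on.

\subsection{The monodromy}

Let $R_\theta$ be a circle action on a closed two-sided hypersurface $Y\subset X$. The associated \emph{Dehn twist} is $(y,s)\mapsto(R_{2\pi s}y,s)$ on a collar $Y\times[0,1]$, and the identity elsewhere. Consider
\begin{equation}\label{eq:action}
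R_\theta(u,v,w)=\big(e^{ia\theta/p}u,\ e^{i(p-a)\theta/p}v,\ e^{i\theta/p}w\big).
\end{equation}
As $R_{2\pi}=h$, this is a circle action on $\bC^3/\mu_p$. It multiplies $t$ by $e^{i\theta}$, and so preserves the link $L(p^2,pq-1)$.

\begin{lemma}\label{lem:twist}
The monodromy $\varphi$ is the Dehn twist along $\partial B_{p,q}\subset X$ associated to \eqref{eq:action}, for a suitable orientation of the collar. It is topologically isotopic to the identity.
\end{lemma}

\begin{proof}
Take two small concentric balls $W'\subset W\subset\bC^3/\mu_p$. After shrinking $\Delta$, we can trivialise $\cX\setminus W'$ over $\Delta$, preserving the radius on $W\setminus W'$. Lift the rotation of the base using $R_\theta$ on $W'$ and the trivialisation outside $W$, and interpolate in between. The monodromy is then supported in $W\setminus W'$. There it is the twist by the loop of diffeomorphisms of the link which compares the two lifts. Letting $|t|\to0$ deforms this loop to \eqref{eq:action}.

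The map $H_2(X\setminus B_{p,q};\bQ)\to H_2(X;\bQ)$ is onto, and $H_2(X;\bZ)$ is torsion-free. So $\varphi$ acts trivially on homology. A homeomorphism of a closed simply connected four-manifold with this property is isotopic to the identity \cite{Perron,Quinn,GGHKP}.
\end{proof}

\section{A parity constraint}\label{sec:parity}

\subsection{Statement}

Throughout this section, $\cY\to A$ is a proper holomorphic submersion onto an annulus, with $\cY$ K\"ahler. We assume that its fibres are simply connected surfaces with $p_g=1$. In particular, $b^+=3$ and $\chi(\cO)=2$.

\begin{definition}
A holomorphic section $s$ of a line bundle $L$ on $\cY$ is \emph{neutral} if $s\colon\cO\to L$ induces an isomorphism on the cohomology of each fibre. We write $\sigma(s)$ for the resulting nowhere vanishing section of $\lambda(L)\otimes\lambda(\cO)^{-1}$.
\end{definition}

Suppose that the monodromy of $\cY$ is smoothly trivial, and let $Y$ be a fibre. Identify a collar of the boundary of a closed disc $D$ with a closed sub-annulus of $A$ carrying its fundamental group. Then the family extends from this collar to a smooth bundle $Y\times D\to D$. As $H^2(Y\times S^1;\bZ)=H^2(Y;\bZ)$, the line bundle $L$ and the canonical fibrewise spin$^c$ structure also extend. Choose extensions of these, and of metrics and connections. We get a family of twisted Dirac operators $\cD^L$ over $D$. On the collar, it is a multiple of
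$$
\dbar+\dbar^*\colon\Omega^{0,0}(L)\oplus\Omega^{0,2}(L)\to\Omega^{0,1}(L).
$$
So its determinant line extends $\lambda(L)$ over $D$. A nowhere vanishing section over $\partial D$ of a line bundle on $D$ has a \emph{degree}, namely its winding number in any trivialisation over $D$.

\begin{proposition}\label{prop:parity}
If the monodromy of $\cY$ is smoothly trivial and $s$ is neutral, then $\deg\sigma(s)$ is even.
\end{proposition}

\subsection{Monopoles over the boundary}

We use the standard description of the Seiberg--Witten equations on a K\"ahler surface with $b_1=0$; see \cite{FM_obstruction} or \cite[Chapter 3]{Nicolaescu}. Take the canonical spin$^c$ structure twisted by $L$, and perturb the equations by a large multiple of the K\"ahler form, with Taubes' sign. Then:

\begin{itemize}
\item Gauge equivalence classes of solutions correspond to divisors in $|L|$. The solution associated to a section $s$ is obtained from $(\dbar_L,s)$ by a complex gauge transformation $e^\phi$, for a unique real function $\phi$, which depends smoothly on the data.
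\item Identify $i\Omega^1\simeq\Omega^{0,1}$ and $i\Omega^0\oplus i\Omega^+\simeq\Omega^{0,0}\oplus\Omega^{0,2}$. With suitable normalisations, the linearised equations together with gauge fixing, at a solution with spinor $s$, are
\begin{equation}\label{eq:linearised}
\cP_s(\alpha,f,\beta)=\big(\dbar^*\alpha-c\,\bar sf,\ \ \dbar\alpha-c'\,\bar s\beta,\ \ \dbar f+\dbar^*\beta+s\alpha\big).
\end{equation}
Here $\alpha\in\Omega^{0,1}$, $f\in\Omega^{0,0}(L)$, $\beta\in\Omega^{0,2}(L)$, and $c,c'>0$ are constants.
\end{itemize}

The operator \eqref{eq:linearised} has the form $\delta+\delta^*$, where $\delta$ is the differential on the mapping cone of $s\colon\Omega^{0,*}\to\Omega^{0,*}(L)$, and the inner products on the summands are suitably weighted. If $s$ is neutral then the cone is acyclic, so $\cP_s$ is invertible. Moreover, $h^0(L)=1$. Thus over each point of $\partial D$ the moduli space is a single, transversely cut out point. Scaling $\phi$ to zero is a homotopy through invertible operators, so we may ignore $\phi$ when working with \eqref{eq:linearised}.

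\subsection{Proof of Proposition \ref{prop:parity}}

At any configuration over any point of $D$, the linearised operator is a compact perturbation of $(d^*\oplus d^+)\oplus\cD^L$. Compact perturbations form a contractible space. So the loop of invertible operators $\cP_s$ over $\partial D$ determines a relative index
$$
k(L,s)\in KO(D,\partial D)\simeq\bZ/2.
$$
This group is detected by $w_2$, and realification $K(D,\partial D)\to KO(D,\partial D)$ is reduction mod 2. The section $1$ of $\cO$ is also neutral, so Proposition \ref{prop:parity} follows from the next two lemmas.

\begin{lemma}\label{lem:difference}
We have $k(L,s)-k(\cO,1)\equiv\deg\sigma(s) \bmod 2$. Moreover, $k(L,s)$ is unchanged if the loop $\cP_s$ is conjugated by a loop of gauge transformations.
\end{lemma}

\begin{proof}
The operator $d^*\oplus d^+$ is injective, and its cokernel is a rank four real vector bundle $H$ over $D$. Over $\partial D$ we have $H=H^0(\cO)\oplus H^2(\cO)$. There $\cD^L$ is onto, since $H^1(L)=0$, and its kernel is $H^0(L)\oplus H^2(L)$. Complex Fredholm operators of index two fail to be onto only in real codimension six. So after a complex linear compact perturbation over the interior of $D$, we may assume that $\cD^L$ is onto everywhere. Its kernel $K^L$ is then a rank two complex bundle, with determinant $\lambda(L)$.

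The operators $\cP_{\varepsilon s}$ are invertible for all $\varepsilon>0$. Write the domain as $K^L\oplus(K^L)^\perp$, and the target as $H\oplus H^\perp$. For small $\varepsilon$, the block $(K^L)^\perp\to H^\perp$ is invertible. Its Schur complement is $\varepsilon\psi_s+O(\varepsilon^2)$, where
$$
\psi_s\colon K^L\to H,\qquad \psi_s(f,\beta)=\text{harmonic part of }(-c\,\bar sf,\,-c'\,\bar s\beta).
$$
On each summand, $\psi_s$ is a constant times the adjoint of the isomorphism $s\colon H^i(\cO)\to H^i(L)$. In particular it is invertible, and $k(L,s)$ is the difference class $[K^L,H;\psi_s]$. Hence
$$
k(L,s)-k(\cO,1)=[K^L,K^{\cO};\psi_1^{-1}\psi_s].
$$
The map $\psi_1^{-1}\psi_s$ is the adjoint of multiplication by $s$. It is complex linear, and homotopic to the inverse of multiplication by $s$. So the right-hand side is the realification of a complex class of degree $\pm\deg\sigma(s)$.

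Finally, since $H^1(Y;\bZ)=0$, every loop of gauge transformations is homotopic to a loop of constants $e^{i\ell\theta}$. Conjugating by this loop multiplies $\psi_s$ by $e^{\pm i\ell\theta}$. As $K^L$ has rank two, the class changes by $2\ell\equiv0$.
\end{proof}

\begin{lemma}\label{lem:vanishing}
If $s$ is neutral, then $k(L,s)=0$.
\end{lemma}

\begin{proof}
Extend the perturbation of the Seiberg--Witten equations generically from the collar to $D$. As $b^+=3>\dim D$, there are no reducible solutions. The fibrewise index is zero, so the parametrised moduli space is a compact smooth surface. Its boundary is a single circle, which maps diffeomorphically to $\partial D$. Let $M$ be the component containing this circle, and let $\varpi\colon M\to D$ be the projection.

The surface $M$ is homotopy equivalent to a graph, and the gauge group is connected. So we can choose a continuous family of solutions representing the points of $M$. Let $\cP$ be the family of linearised operators at these solutions. It is a compact perturbation of $\varpi^*((d^*\oplus d^+)\oplus\cD^L)$. Over $\partial M$ it agrees with $\cP_s$, up to a loop of gauge transformations. By Lemma \ref{lem:difference}, its relative index is $\varpi^*k(L,s)$.

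On the other hand, $TM$ is the kernel of the surjective operator obtained from $\cP$ by adding $\varpi^*TD$ to its domain. Therefore
\begin{equation}\label{eq:tangent}
\varpi^*k(L,s)=[TM,\varpi^*TD;d\varpi]\in KO(M,\partial M).
\end{equation}
Forgetting the boundary, we see that $TM$ is stably trivial, so $M$ is orientable. Orient it so that $\varpi$ has degree one.

Now evaluate $w_2$ of \eqref{eq:tangent} on $[M,\partial M]$. The left-hand side gives $k(L,s)$. For the right-hand side, note that $d\varpi$ matches the vector fields tangent to $\partial M$ and $\partial D$. So we get the difference of the Euler numbers relative to these fields, which is $\chi(M)-\chi(D)$. An orientable surface with one boundary circle has odd Euler characteristic, so this is even.
\end{proof}

\section{Quillen metrics and modular units}\label{sec:quillen}

\subsection{Background}

The determinant line of a family of Dirac operators carries the Quillen metric and the Bismut--Freed connection. We need three results about these.

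\begin{theorem}[\cite{BF,BGS}]\label{thm:BF}
For a smooth family of closed even-dimensional spin$^c$ manifolds, twisted by a line bundle $L$ with unitary connection, the Chern form of the Bismut--Freed connection is, up to a fixed sign, the degree two part of the fibre integral
$$
\int \widehat A\wedge e^{c_1/2}\wedge\ch(L).
$$
Here $\widehat A$ and $c_1$ are the Chern--Weil forms of the vertical tangent bundle and of the spin$^c$ structure. Suppose that the family and $L$ are holomorphic, and that the geometric data come from a K\"ahler form on the total space and a Hermitian metric on $L$. Then the Bismut--Freed connection is the Chern connection of the Quillen metric on $\lambda(L)$.
\end{theorem}

\begin{theorem}[\cite{BL,BGS}]\label{thm:BL}
Let $F$ be a smooth divisor in a compact K\"ahler manifold $Y$. Fix K\"ahler metrics on $Y$ and $F$, and a Hermitian metric on $\cO(F)$. There is a current $\Theta$ on $Y$, of mixed degree, with the following property. For each Hermitian holomorphic line bundle $L$, the logarithm of the Quillen norm of the canonical isomorphism
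$$
\lambda(L)\otimes\lambda(L(-F))^{-1}\simeq\lambda(L|_F)
$$
is $\int_Y\Theta\wedge\ch(L)$. Changing the metric on $L|_F$ changes the logarithm of the Quillen metric on $\lambda(L|_F)$ by a fixed multiple of $\int_F\operatorname{Td}(F)\wedge\widetilde\ch$, where $\widetilde\ch$ is the Bott--Chern form of the two metrics.
\end{theorem}

The first statement is the Bismut--Lebeau immersion theorem for the Koszul resolution of $\cO_F$, tensored by $L$. The anomaly formulas of \cite{BGS} give the second statement. They also remove the compatibility conditions on the metrics which are assumed in \cite{BL}.

For the third result, recall the curve $F_t$ and the flat bundle $N$ from Lemma \ref{lem:local}. For $0<j<m$, let $b\in\{0,\dots,p-1\}$ be the residue of $jq$ mod $p$. Define the Siegel function
\begin{equation}\label{eq:siegel}
g_j(t)=t^{\frac{p}{12}-\frac{b(p-b)}{2p}}\prod_{n\ge0}\big(1-\xi^jt^{np+b}\big)\prod_{n\ge1}\big(1-\xi^{-j}t^{np-b}\big).
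\end{equation}
The two products are holomorphic and nowhere zero on $|t|<1$. (When $b=0$, this uses $\xi^j\neq1$.) As $N^j$ is non-trivial of degree zero, it has no cohomology, so $\lambda(N^j)$ has a canonical generator.

\begin{theorem}[\cite{RS}]\label{thm:RS}
For flat metrics on $F_t$ and $N^j$, the Quillen norm of the canonical generator of $\lambda(N^j)$ is $|g_j(t)|^{\pm1}$. The sign depends only on conventions.
\end{theorem}

This is Kronecker's second limit formula: the regularised determinant of the Laplacian on $N^j$ is $|g_j|^2$. To compare with the usual form, use $z^p$ to write $F_t=\bC^*/t^{p\bZ}$. The exponent of $t$ in \eqref{eq:siegel} is then $\frac p2B_2(b/p)$, where $B_2(x)=x^2-x+\frac16$.

\subsection{A unit with a simple pole}

For $y\in\{-2,-1,0,1\}$, set
$$
j_y=2p+ay,\qquad (c_{-2},c_{-1},c_0,c_1)=(-1,3,-3,1).
$$
Since $0<a<p$, we have $0<j_y<m$; this is why we took $m=3p$. The $j_y$ are in arithmetic progression, so
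\begin{equation}\label{eq:third}
\sum_yc_yP(j_y)=0\quad\text{for every polynomial $P$ of degree at most two.}
\end{equation}

\begin{lemma}\label{lem:unit}
The product $G=\prod_yg_{j_y}^{c_y}$ is $t^{-1}$ times a nowhere vanishing holomorphic function on $|t|<1$.
\end{lemma}

\begin{proof}
We have $j_yq\equiv y \bmod p$, and $|y|\le p$. So the residue $b$ attached to $j_y$ satisfies $b(p-b)=|y|(p-|y|)$. The exponent of $t$ in $g_{j_y}$ is therefore
$$
\frac p{12}+\frac{y^2}{2p}-\frac{|y|}2 .
$$
The first two terms are killed by the third difference. The last one contributes $-\frac12(-2+3+0+1)=-1$.
\end{proof}

\subsection{Non-triviality of the monodromy}

Choose $n\ge0$ distinct points of $S$ lying outside $|Q|\le2r$. These give constant sections of $\cX\to\Delta$. Blowing them up gives a Wahl degeneration with general fibre $X\#n\overline{\bC\bP}{}^2$, whose monodromy is the same Dehn twist $\varphi$.

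\begin{theorem}\label{thm:nontrivial}
For $k$ odd and $n\ge0$, the diffeomorphism $\varphi^k$ of $X\#n\overline{\bC\bP}{}^2$ is not smoothly isotopic to the identity.
\end{theorem}

\begin{proof}
Restrict the blown-up family to a relatively compact annulus in $\Delta^*$ around the origin, and let $\cY$ be its pull-back to the $|k|$-fold cover. By Proposition \ref{prop:family}, this satisfies the standing assumptions of Section \ref{sec:parity}. Suppose that its monodromy $\varphi^{|k|}$ is smoothly trivial. Choose a Hermitian metric on $\cO(F)$, and extend all the data over a disc $D$ as before. For $\cO(jF)$, use the $j$th power of the chosen extension of $\cO(F)$, with the induced metric and connection.

Let $s$ be the canonical section of $\cO(F)$. On each fibre there is an exact sequence
$$
0\to\cO((j-1)F)\xrightarrow{\ s\ }\cO(jF)\to N^j\to0 .
$$
For $0<j<m$, the last term has no cohomology. So $s^j$ is neutral for $0\le j<m$, and $\tau_j=\sigma(s^j)/\sigma(s^{j-1})$ is a nowhere vanishing holomorphic section of
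$$
\kappa_j=\lambda(\cO(jF))\otimes\lambda(\cO((j-1)F))^{-1}
$$
over the collar. By Proposition \ref{prop:parity}, each $\tau_j$ has even degree. Hence so does the section
$$
\tau=\bigotimes_y\tau_{j_y}^{c_y}\qquad\text{of}\qquad\kappa=\bigotimes_y\kappa_{j_y}^{c_y}.
$$

We now compute $\deg\tau$ directly. The total space over $D$ has real dimension six. So by Theorem \ref{thm:BF}, the curvature of $\lambda(\cO(jF))$ at each point of $D$ is a polynomial in $j$ of degree at most three. The curvature of $\kappa_j$ then has degree at most two. By \eqref{eq:third}, the connection $\nabla$ on $\kappa$ is flat on all of $D$. On the collar, $\nabla$ is a Chern connection and $\tau$ is holomorphic. Therefore
\begin{equation}\label{eq:degree}
\deg\tau=\frac1{2\pi i}\int_{\partial D}\tau^{-1}\nabla\tau=\frac1{2\pi i}\int_{\partial D}\partial\log\|\tau\|^2 .
\end{equation}

Next, fix a point of the collar. Under $\kappa_j\simeq\lambda(N^j)$, the section $\tau_j$ corresponds to the canonical generator, up to sign. Give $F_t$ a flat metric, and apply Theorem \ref{thm:BL}, first to restrict to $F_t$ and then to pass to the flat metric on $N^j$. The two metrics on $N^j$ are $j$th powers of fixed metrics on $N$. As $X_t$ is a complex surface and $F_t$ is a curve, both correction terms are polynomials in $j$ of degree at most two. With Theorem \ref{thm:RS}, this gives
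$$
\log\|\tau_j\|=\pm\log|g_j(t)|+P_t(j),\qquad \deg P_t\le2 .
$$
By \eqref{eq:third} again, $\|\tau\|=|G(t)|^{\pm1}$. The circle $\partial D$ winds $\pm k$ times around $t=0$. So \eqref{eq:degree} and Lemma \ref{lem:unit} give $\deg\tau=\pm k$. This is odd, a contradiction.
\end{proof}

Together with Proposition \ref{prop:family} and Lemma \ref{lem:twist}, this proves Theorem \ref{thm:main}.

\section{Applications}\label{sec:applications}

\subsection{Dehn twists along lens spaces}

\begin{corollary}
For all coprime $0<q<p$, there is an embedding of $B_{p,q}$ in a simply connected minimal projective surface with $b^+=3$, such that the Dehn twist along $\partial B_{p,q}$ given by \eqref{eq:action} is exotic. In particular, no odd power of the boundary twist of $B_{p,q}$ is smoothly isotopic to the identity relative to the boundary, even after blowing up any number of interior points.
\end{corollary}

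\begin{proof}
The first claim restates Theorem \ref{thm:main}. An isotopy of $B_{p,q}\#n\overline{\bC\bP}{}^2$ relative to the boundary would extend by the identity to $X\#n\overline{\bC\bP}{}^2$. So it is enough to show that the proof of Theorem \ref{thm:nontrivial} also applies with the blown-up points in $B_{p,q}$.

For this, take the holomorphic sections over the annulus given by $n$ distinct orbits of the complexification of \eqref{eq:action}. These are single-valued, because the action on $\bC^3/\mu_p$ has weight one on $t$. They are disjoint from $F$ if $w\neq0$, and they lie in $W'$ if the annulus is thin. The lift of the rotation used in Lemma \ref{lem:twist} preserves them. So the monodromy of their blow-up is the boundary twist of $B_{p,q}\#n\overline{\bC\bP}{}^2$, and the rest of the argument is unchanged.
\end{proof}

\subsection{Symplectic Torelli groups}

The symplectic Torelli group consists of the symplectic mapping classes which act trivially on homology. Donaldson asked whether, for a closed simply connected four-manifold, it is generated by squares of Dehn twists in Lagrangian spheres. The first counterexamples are in \cite{KLMM3}, and are products of Dehn twists. Wahl degenerations give counterexamples of a different origin, with $b^+=3$.

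\begin{corollary}
There are K\"ahler surfaces homeomorphic to a K3 surface, and to $3\bC\bP^2\#l\,\overline{\bC\bP}{}^2$ for each $l\ge19$, with a symplectic Torelli class which is smoothly non-trivial, and is smoothly isotopic to a map supported in a rational homology ball. In particular, this class is not a product of squared Dehn twists and their inverses.
\end{corollary}

\begin{proof}
Use $p$ odd in the first case, and $p$ even with $l-19$ blow-ups in the second. The total space over an annulus is K\"ahler, so symplectic parallel transport represents $\varphi$ by a symplectomorphism. Now apply Theorem \ref{thm:main}, and recall that the square of a Dehn twist in a Lagrangian two-sphere is smoothly trivial \cite{Seidel}.
\end{proof}

\subsection{Smooth fillings}

A smooth proper family over a disc is a trivial smooth bundle. So Theorem \ref{thm:nontrivial} also gives the following.

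\begin{corollary}
The family $\cX|_{\Delta^*}$ is trivial as a topological fibre bundle. However, its pull-back under $t\mapsto t^k$, for $k$ odd, does not extend over the origin as a $C^\infty$ fibre bundle. In particular, it does not extend to a smooth proper family of complex surfaces.
\end{corollary}

\end{document}
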